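\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\nc}{\newcommand}
\nc{\bC}{\mathbb C}\nc{\bD}{\mathbb D}\nc{\bH}{\mathbb H}\nc{\bL}{\mathbb L}
\nc{\bP}{\mathbb P}\nc{\bR}{\mathbb R}\nc{\bZ}{\mathbb Z}
\nc{\cA}{\mathcal A}\nc{\cC}{\mathcal C}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}
\nc{\cG}{\mathcal G}\nc{\cH}{\mathcal H}\nc{\cI}{\mathcal I}\nc{\cK}{\mathcal K}
\nc{\cL}{\mathcal L}\nc{\cM}{\mathcal M}\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}
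\nc{\cQ}{\mathcal Q}\nc{\cS}{\mathcal S}\nc{\cU}{\mathcal U}
\nc{\g}{\mathfrak g}\nc{\h}{\mathfrak h}\nc{\fk}{\mathfrak k}
\nc{\fm}{\mathfrak m}\nc{\fb}{\mathfrak b}
\nc{\tS}{\widetilde{\mathcal S}}\nc{\tY}{\widetilde Y}
\nc{\torus}{\bC^\times}\nc{\eu}{\mathsf e}\nc{\db}{\bar\partial}
\nc{\git}{/\!\!/}\nc{\ve}{\varepsilon}
\nc{\IC}{\operatorname{IC}}\nc{\pr}{\operatorname{pr}}

\title{Purity of perverse coherent sheaves on Higgs branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that simple perverse coherent sheaves on Higgs branches, including all affine Nakajima quiver varieties and hypertoric varieties, are pointwise pure. As a result, the perverse coherent basis has a Kazhdan--Lusztig characterization. We also obtain these sheaves from vector bundles on Kirwan resolutions. The main tool is a vanishing theorem for instanton bundles on singular hyperk\"ahler cones.
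\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Perverse coherent bases}
Perverse coherent sheaves are due to Bezrukavnikov and Arinkin \cite{Bez00, AB10}. On the nilpotent cone, the classes of the simple ones form a canonical basis in the sense of Kazhdan and Lusztig. This was predicted by Ostrik \cite{Ost00} and proved by Bezrukavnikov \cite{Bez06, Bez09}. Similar results hold for the affine Grassmannian of $GL_n$ \cite{FF21} and for its convolution varieties \cite{DK26}. These proofs all rest on a passage to constructible sheaves on an affine flag variety, where Deligne's theory of weights applies.

Dumanski \cite{Dum25} defined perverse coherent sheaves on any conical symplectic singularity, replacing group orbits by symplectic leaves and equivariant sheaves by Poisson sheaves. The simple objects are the IC-extensions of simple Poisson modules on leaves, and they give a basis of the Grothendieck group. The goal stated there is a theory of canonical bases for symplectic singularities. The basis is expected to have properties of Kazhdan--Lusztig type \cite[Sections 1.3.4 and 5.3]{Dum25}, and quiver varieties and hypertoric varieties are named as cases to be studied.

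We confirm this expectation for Higgs branches. No dual group is available in this generality, and we work entirely on the coherent side.

\subsection{Higgs branches and weights}
Let $M$ be a symplectic representation of a complex reductive group $G$, possibly disconnected, with moment map $\mu$. The \textbf{Higgs branch} is the reduced scheme $X=\mu^{-1}(0)\git G$. Dilations of $M$ grade $\bC[X]$, and the Poisson bracket has degree $-2$. We assume that $X$ is a symplectic singularity. This holds for the affine Nakajima varieties of all quivers \cite{BS21}, for hypertoric varieties \cite{HSS20}, and for nilpotent cones of classical type \cite{KP82}.

Near a point $x$, the Poisson space $X$ is isomorphic to the Higgs branch of the symplectic slice at $x$. The Euler field of this local cone differs from that of $X$ by a Hamiltonian field. It therefore acts on the analytic stalk at $x$ of any graded Poisson sheaf. We call this operator $\epsilon_x$. At the vertex it is the grading operator.

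Let $E$ be a simple graded Poisson module on a leaf $S$ of dimension $2m$. For $x\in S$, the operator $\epsilon_x$ acts on the fiber of $E$ by an integer $w(E)$ independent of $x$ (Lemma~\ref{lem: weight}), the \textbf{weight} of $E$. We call $E$ \textbf{normalized} if $w(E)=m$. Exactly one grading shift of $E$ is normalized. We write $\IC(E)=\IC(S,E[m])$.

\subsection{Main results}

\subsubsection{Purity}
Our main result is a coherent counterpart of Gabber's purity theorem.

\begin{mainthm}\label{thm: A}
Let $E$ be a normalized simple graded Poisson module on a leaf of $X$. For all $x\in X$ and $k\in\bZ$, the eigenvalues of $\epsilon_x$ on $\cH^{-k}(\IC(E))\otimes\bC_x$ are integers $\geq k$. In particular, $H^{-k}(X,\IC(E))$ lives in degrees $\geq k$.
\end{mainthm}

\subsubsection{The canonical basis}
Let $K(X)$ be the Grothendieck group of graded coherent Poisson sheaves. It is a $\bZ[q^{\pm1}]$-module, where $q$ raises weights by one. Grothendieck duality $\bD$, taken with respect to $\omega_X[\dim X]$, is an antilinear involution of $K(X)$.

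Let $R(S)$ be the free abelian group on the normalized simple modules on a leaf $S$, and let $\cI$ be the ideal of $\overline S$. Define the local character along $S$ by
\[
\chi_S\colon K(X)\to R(S)((q)),\qquad \chi_S[\cM]=\sum_{n\geq0}\bigl[(\cI^n\cM/\cI^{n+1}\cM)|_S\bigr].
\]
Put $\bL=\{b\in K(X)\mid \chi_S(b)\in R(S)[[q]]\text{ for all }S\}$ and $b_E=(-1)^m[\IC(E)]$.

\begin{mainthm}\label{thm: B}
The classes $b_E$, with $E$ normalized, form a $\bZ[q]$-basis of $\bL$ and a $\bZ$-basis of $\bL\cap\bD\bL$. If $E$ lives on $S$, then $b_E$ is the unique element of $\bL\cap\bD\bL$ such that
\[
\chi_S(b_E)\equiv[E],\qquad \chi_{S'}(b_E)\equiv0\quad\text{for }S'\neq S\qquad \pmod q .
\]
\end{mainthm}

This description does not mention the t-structure. As in Kazhdan--Lusztig theory, it gives a recursion for the basis (Remark~\ref{rem: algorithm}).

\subsubsection{A formula for the IC-extension}
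Kirwan's blow-ups give a smooth Deligne--Mumford stack $\tS$ and a proper map $\pi\colon\tS\to\overline S$, \'etale over $S$, with a normal crossing exceptional divisor $D$. The symplectic volume form, viewed as a section of $K_{\tS}+D$, has divisor $2\Delta$ for an integral divisor $\Delta$.

\begin{mainthm}\label{thm: C}
Let $E$ be a simple graded Poisson module on $S$. Its pullback extends canonically to a vector bundle $\cE$ on $\tS$, and
\[
R\pi_*\,\cE(\Delta)[m]\simeq\IC\bigl(S,(E\otimes\pi_*\cO|_S)[m]\bigr).
\]
In particular, $\IC(E)$ is a direct summand of the left-hand side.
\end{mainthm}

Thus the IC-extension is obtained by twisting with a square root of the log canonical bundle, and no truncation is needed.

\subsubsection{The method}
All three theorems follow from one vanishing theorem, Theorem~\ref{thm: vanishing}. A leaf is hyperk\"ahler but not complete. We show that the logarithm of the volume of the gauge orbits is the potential of a complete HKT (hyperk\"ahler with torsion) metric. This potential has bounded gradient, and the metric is comparable to a logarithmic metric on $(\tS,D)$. An $L^2$-estimate then kills the cohomology above the middle degree.

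The quaternionic Kodaira identities and the role of $K^{1/2}$ are due to Verbitsky \cite{Ver02}, who also proved vanishing above the middle degree on compact hyperk\"ahler manifolds \cite{Ver07}. For isolated singularities, Theorem~\ref{thm: vanishing} is close to the theorem of Nagatomo and Nitta on instanton bundles over twistor spaces \cite{NN97}. The use of a potential with bounded gradient goes back to Donnelly--Fefferman \cite{DF83} and Gromov \cite{Gro91}. Our strategy is modeled on the $L^2$ proof of Zucker's conjecture \cite{SS90}. Metrics on quiver varieties were studied through real blow-ups in \cite{DR24}.

\subsection{Directions for further research}
We do not prove purity for symplectic singularities other than Higgs branches. By \cite{Oda26}, every symplectic singularity is a hyperk\"ahler cone, so we expect Theorem~\ref{thm: A} to hold for the corresponding grading. The main missing piece is control of the metric near the leaves, which Section~\ref{sec: kirwan} provides for Higgs branches.

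\subsection{How the paper is organized}
Section~\ref{sec: kirwan} constructs $\tS$ and describes the hyperk\"ahler structure near $D$. Section~\ref{sec: vanishing} proves the vanishing theorem. Section~\ref{sec: perverse} relates Poisson modules to instanton bundles and proves Theorems~\ref{thm: A}--\ref{thm: C}. Section~\ref{sec: examples} contains examples.

\section{Kirwan resolutions of leaves}\label{sec: kirwan}

Here and in Section~\ref{sec: vanishing}, $G$ and $M$ are arbitrary. We write $a\lesssim b$ if $a\leq Cb$ for a constant $C$, and $a\asymp b$ if also $b\lesssim a$.

\subsection{Slices}
Fix a maximal compact subgroup $K\subset G$. Choose a $K$-invariant Hermitian product on $M$ such that $\omega(v,w)=\langle v,Jw\rangle$, with $J$ antiunitary and $J^2=-1$. Then $M$ is a module over the quaternions $\bH$. Orthogonal complements in $\g$ refer to the trace form of a fixed faithful representation.

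Put $Z=\mu^{-1}(0)$ and $Z_0=\{p\mid \g p\perp p,\ \g p\perp Jp\}$. The set $Z_0$ is stable under $\bH^\times$. By the Kempf--Ness theorem, it meets exactly the closed orbits in $Z$, each in one $K$-orbit. Applying the definition to commutators, we get for $p\in Z_0$:
\begin{equation}\label{eq: moment}
\g p\perp J\g p,\qquad \langle\xi p,\eta p\rangle\in\bR\quad\text{for }\xi,\eta\in\fk .
\end{equation}

The \textbf{slice} at $x\in Z_0$ is the $G_x$-module $N=(\g x\oplus J\g x)^\perp$. It contains $x$. We use the following normal form \cite{Los06}, \cite[Theorem 1.3]{May}. A saturated analytic neighborhood of $x$ is isomorphic, as a Hamiltonian $G$-space, to a saturated neighborhood of the zero section in
\begin{equation}\label{eq: model}
G\times^{G_x}\bigl((\g/\g_x)^*\oplus N\bigr),
\end{equation}
the Hamiltonian reduction of $T^*G\times N$ by $G_x$. Here $Z$ corresponds to $G\times^{G_x}Z(N)$, where $Z(N)$ is the zero fiber of the moment map of $N$. So near $x$, the space $X$ is the Higgs branch of $N$, and the leaf through $x$ is $N^{G_x}$.

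Restriction to $N$ gives a germ of a $G_x$-equivariant map $\Psi\colon N\to M$. After a linear change in $N$, we have $d\Psi_0(n)=n+\lambda(n)x$ for an equivariant linear map $\lambda\colon N\to\g_x^\perp$. Replacing $\Psi(n)$ by $e^{-\lambda(n)}\Psi(n)$ does not change the map to the quotient stack. So we may assume
\begin{equation}\label{eq: Psi}
\Psi(n)=x+n+O(n^2).
\end{equation}

\subsection{The resolution}
Let $H\subset G$ be the complexification of a closed subgroup of $K$. Let $\Gamma$ be the connected reductive subgroup with Lie algebra $\gamma=\g^H\cap\h^\perp$. It centralizes $H$ and is isogenous to the identity component of $N_G(H)/H$. By \cite{Lun75}, the map $M^H\git\Gamma\to M\git G$ is finite, and a point of $M^H$ has a closed $G$-orbit if and only if it has a closed $\Gamma$-orbit. Put
\[
Y=\{p\in Z^H\mid Gp\text{ is closed},\ \dim G_p=\dim H\},\qquad Y_0=Y\cap Z_0 .
\]
The set $Y$ is open in the zero fiber of the moment map for $\Gamma$ on $M^H$, and $\Gamma$ acts on it with finite stabilizers. Hence
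\[
\cS=[Y/\Gamma]=[Y_0/(\Gamma\cap K)]
\]
is a hyperk\"ahler orbifold. It may be disconnected and may have generic stabilizers. Let $2m$ be its complex dimension and $\sigma$ its holomorphic symplectic form. A tangent vector at $p\in Y_0$ is identified with its \textbf{horizontal lift}, an element of $M^H\cap(\g p\oplus J\g p)^\perp$.

Recall Kirwan's procedure \cite{Kir85, Rei89}. For $d=\dim G,\dots,\dim H+1$ in turn, blow up the smooth locus of points whose stabilizer has dimension $d$, and remove the strict transform of its saturation. Starting from $M$, we get a smooth variety $\widetilde M$ with stabilizers of dimension $\leq\dim H$ and with a good quotient projective over $M\git G$. The procedure commutes with passage to saturated open subsets, to Luna slices, and to smooth closed invariant subvarieties.

Let $\tY\subset\widetilde M^H$ be the closure of $Y$. Put $\tS=[\tY/\Gamma]$ and $D=\tS\setminus\cS$. By \cite{Lun75} again, $\tS$ is a separated Deligne--Mumford stack whose coarse space is projective over $X$. Let $\pi\colon\tS\to X$ be the projection. Two properties describe $\tS$ recursively.

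\begin{enumerate}
\item[(L)] Let $x\in Z_0^H$ have slice $N=N^{\g_x}\oplus N'$, and put $V=(N^{\g_x})^H$. Primes will denote the objects attached to the triple $(G_x,N',H)$. Take $H$-fixed points in \eqref{eq: model}, and note that $\Gamma$ is transitive on the component of $(G/G_x)^H$ through the base point. We find that, over a neighborhood of $x$ in $M^H\git\Gamma$,
\[
\tY=\Gamma\times^{\Gamma\cap G_x}(V\times\tY').
\]
So over this neighborhood $V\times\tS'$ is a proper \'etale cover of $\tS$, compatible with $\sigma$ and $D$.
\item[(C)] Let $M^\g=0$. If $\g=\h$, then $\tS$ is a point. Otherwise the first center is the origin, and the later steps commute with dilations. Let $\tS^\circ$ be the part of $\tS$ over $X\setminus\{0\}$. Then $B=[\tS^\circ/\torus]$ is proper, and $\tS$ is the total space of $\cO_B(-1)$. We call this the \textbf{conical case}.
\end{enumerate}

\begin{lem}\label{lem: charts}
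Every point of $\tS$ is the origin of a chart of the following form. There are groups $G=H_0\supset H_1\supset\dots\supset H_{r+1}\supset H$ with $\h_{r+1}=\h$. Put $N_0'=M$. For $1\leq j\leq r+1$, the group $H_j$ is the stabilizer in $H_{j-1}$ of an $H$-fixed point $x_j\in Z_0(N'_{j-1})$, with slice $N_j=N_j^{\h_j}\oplus N_j'$ and map $\Psi_j$. We have $x_j\neq0$ for $j\geq2$.

The coordinates are $t_1,\dots,t_r\in\bC$ and $z_j\in V_j=(N_j^{\h_j})^H$, with $z_j\perp x_j$ for $j\geq2$. The chart is the lift to $\tY$ of
\begin{equation}\label{eq: chart}
y=\Psi_1\Bigl(z_1+t_1\Psi_2\bigl(z_2+\dots+t_r\Psi_{r+1}(z_{r+1})\bigr)\Bigr).
\end{equation}
In it, $D=\{t_1\cdots t_r=0\}$, and $\sigma^m$ is $\prod t_j^{2c_j}$ times a generator of $K_{\tS}+D$, with integers $c_j\geq1$.
\end{lem}

\begin{proof}
The point lies over some $x_1\in Z_0^H$. We induct on $\dim G_{x_1}$. By (L), the point comes from $(0,s)\in V_1\times\tS'$, with $s$ over the vertex. If $\h_1=\h$, take $r=0$.

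Otherwise $s\in B'$ by (C). Represent $s$ by a point of $\tS'^\circ$. It lies over some $x_2\neq0$, and $\dim H_2<\dim H_1$. By induction this point has a chart with coordinates $z_2\in V_2,\ t_2,\dots$. The Euler field is tangent to $D$, and its $V_2$-component at the origin is $x_2$. So the condition $z_2\perp x_2$ cuts out a transversal to the $\torus$-orbits, and multiplication by $t_1$ gives a chart at $s$. The symplectic form of $\cS'$ has weight $2$. This gives the claim about $\sigma^m$, with $2c_1=\dim\cS'$.
\end{proof}

So $\tS$ is smooth and $D$ has normal crossings. We define $\Delta$ by $\operatorname{div}\sigma^m=2\Delta$. In a chart, $\Delta=\sum c_j\{t_j=0\}$.

\begin{lem}\label{lem: pi1}
In the conical case, every component of $B$ has finite fundamental group.
\end{lem}

\begin{proof}
Let $\overline U$ be the normalization of a component of $\overline Y\git\Gamma$. It is an affine cone. By (L), the image of $D$ in it has codimension $\geq2$. The stabilizers of the symplectic orbifold $\cS$ jump only in codimension $\geq 2$. So, away from codimension $2$, the corresponding component of $\cS$ is a finite gerbe over $\overline U_{\rm reg}$, and $\sigma^m$ trivializes the canonical class of $\overline U$.

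Since $\sigma^m$ is holomorphic on $\tS$, whose coarse space has quotient singularities, $\overline U$ is log terminal. The regional fundamental group of a log terminal singularity is finite \cite{Bra21}. Hence $\pi_1(\overline U_{\rm reg})$ is finite, and so is the fundamental group of the component of $\cS$. The latter surjects onto that of the component of $B$.
\end{proof}

\subsection{Scales in a chart}
Fix a chart \eqref{eq: chart}. Put $T_j=t_1\cdots t_j$ and $\rho_j=|T_j|$, so that $1=\rho_0\geq\rho_1\geq\dots\geq\rho_r$.

For $0\leq l\leq r$, let $M_l\subset M^H$ consist of the vectors fixed by $\h_{l+1}$ and, if $l>0$, orthogonal to $M^{\h_l}$. The $M_l$ are quaternionic subspaces, and $M^H$ is their orthogonal sum. We write $v=\sum v_l$ accordingly.

Put $\fm_j=\h_j\cap\h_{j+1}^\perp$. For $j\leq k\leq r$, let $\gamma_{jk}\subset\fm_j^H$ consist of the elements fixed by $\h_{k+1}$ and, if $k>j$, orthogonal to $\g^{\h_k}$. Then $\gamma=\bigoplus\gamma_{jk}$, compatibly with the real form $\fk$. For $\xi\in\gamma_{jk}$, the block $M_i\to M_l$ of $\xi$ vanishes unless
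\begin{equation}\label{eq: blocks}
j\leq\min(i,l)\leq\max(i,l)=k\qquad\text{or}\qquad i=l>k .
\end{equation}
Indeed, $\xi$ and its adjoint kill $M_i$ for $i<j$, and they commute with $\h_i$ for $i>k$. For $i,l<k$, the matrix coefficients of the block are $\h_k$-invariant functionals of $\xi$, and these vanish if $k>j$.

We say that $t_k\partial_{t_k}$ and the derivatives in $z_{k+1}$ have \textbf{level} $k$. Together, these fields form a frame of the logarithmic tangent bundle. A function $u$ on the chart with values in $M^H$ is \textbf{balanced of level $k$} if
\[
|u_l|\lesssim\min(\rho_l/\rho_k,\ \rho_k/\rho_l)\quad\text{for all }l .
\]

\begin{lem}\label{lem: balanced}
\begin{enumerate}[a)]
\item The function $y_l/T_l$ is holomorphic and equals $x_{l+1}$ at the origin.
\item For $\xi\in\fm_j$, the function $\xi y/T_j$ is holomorphic and equals $\xi x_{j+1}$ at the origin. If $\xi\in\gamma_{jk}$, it is balanced of level $k$.
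\item If $\theta$ has level $k$, then $\theta y/T_k$ is holomorphic and balanced of level $k$. The values at the origin, for the coordinate fields of level $k$, form a basis of $V_{k+1}$.
\item The spaces $\fm_jx_{j+1}$ and $V_{j+1}$, for $0\leq j\leq r$, are mutually orthogonal.
\end{enumerate}
\end{lem}

\begin{proof}
The variables $t_i,z_{i+1},t_{i+1},\dots$ enter $y$ only through $n=t_i\Psi_{i+1}(\cdots)\in N_i'$, and $y$ is $\h_i$-equivariant in $n$. For $l\geq i$, the component $y_l$ therefore vanishes at $n=0$ and is divisible by $t_i$. For $l<i$, the component $y_l$ is invariant, so it has no linear term in $n$. Thus $\theta y_l$ is divisible by $t_i^2$ whenever $l<i\leq k$ and $\theta$ has level $k$.

It follows that $y_l$ and $\theta y_l$ are divisible by $T_l$, and that $\theta y_l$ is divisible by $T_k^2/T_l$ for $l<k$. By \eqref{eq: Psi}, the part of the Taylor series of $y$ that is a multiple of $T_k$ by a constant or by a linear function of $z_{k+1}$ is $T_k(x_{k+1}+z_{k+1})$. This proves a) and c).

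For b), note that $\xi y=\sum_{i\geq j}\xi y_i$. Let $\xi\in\gamma_{jk}$. By \eqref{eq: blocks}, the $l$-th component of $\xi y$ is zero for $l<j$. It is $O(\rho_k)$ for $j\leq l<k$, it is $O(\rho_j)$ for $l=k$, and it is $O(\rho_l)$ for $l>k$. Dividing by $\rho_j$ gives the required bounds.

Part d) follows from the orthogonal decompositions $N_j'=\fm_jx_{j+1}\oplus J\fm_jx_{j+1}\oplus N_{j+1}$.
\end{proof}

By b) and d), the spaces $\g p$ extend to a subbundle $\widetilde\g$ of $M\otimes\cO_{\tY}$. Moreover,
\begin{equation}\label{eq: orbit}
|\xi y|\asymp\sum_j\rho_j|\xi_j|\qquad\text{for }\xi=\sum\xi_j,\quad \xi_j\in\fm_j .
\end{equation}

\subsection{Comparison of metrics}
The hyperk\"ahler structure is defined at the points of $Y_0$, while the charts are holomorphic. We first show that one passes between them by bounded group elements.

\begin{prop}\label{prop: KN}
For $y\notin D$ in a sufficiently small chart, there is $g$ in a fixed compact subset of $\Gamma$ such that $gy\in Y_0$.
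\end{prop}

\begin{proof}
Choose a basis $\xi_a\in\gamma_{j_ak_a}$ of $\gamma\cap\fk$. For a real vector $s=(s_a)$, put
\[
\xi=\sum_a s_a\frac{\rho_{k_a}}{\rho_{j_a}}\xi_a,\qquad p=e^{\sqrt{-1}\,\xi}y,\qquad f_a=\frac{\langle\sqrt{-1}\,\xi_ap,p\rangle}{\rho_{j_a}\rho_{k_a}}\in\bR .
\]
Since $p\in Z^H$, we have $p\in Y_0$ as soon as all $f_a$ vanish.

Let $R$ act on $M_l$ by $\rho_l^{-1}$. By \eqref{eq: blocks}, the operators $R\xi R^{-1}$ and $R^{-1}\xi_aR^{-1}/(\rho_{j_a}\rho_{k_a})$ are polynomial in the $|t_i|$. By Lemma~\ref{lem: balanced}, $Ry$ is a continuous function of the parameters $z$, $|t_i|$ and $t_i/|t_i|$, up to $|t_i|=0$. Hence $f_a$ and its $s$-derivatives are continuous in $s$ and in these parameters.

At $s=0$, $z=0$, $|t|=0$, only the blocks between $M_{j_a}$ and $M_{k_a}$ contribute to $f_a$. So $f_a$ is a combination of $\langle\xi_ax_{j_a+1},x_{k_a+1}\rangle$ and its conjugate. This vanishes by Lemma~\ref{lem: balanced}~d), because $x_{k+1}\in V_{k+1}$.

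Put $u_a=\xi_ay/\rho_{j_a}$. At $s=0$ we have
\[
\partial f_a/\partial s_b=2\operatorname{Re}\langle u_a,u_b\rangle\,\rho_{k_b}/\rho_{k_a}.
\]
This matrix is conjugate to twice the real Gram matrix of the $u_a$. By Lemma~\ref{lem: balanced}, its determinant is bounded away from zero. The implicit function theorem with continuous parameters, uniform over the compact torus of phases, gives a bounded solution $s$ of $f=0$. Then $\xi$ is bounded too.
\end{proof}

For $p\in Y$, define a norm on $M^H$ by
\[
\|v\|_p=|v|+\sup_{\xi\in\g\setminus\h}|\xi v|/|\xi p| .
\]
If $g$ stays in a compact subset of $\Gamma$, then $\|gv\|_{gp}\asymp\|v\|_p$. If $p\in Y_0$, then $\|Jv\|_p=\|v\|_p$. Indeed, $J\xi=\bar\xi J$, and $|\bar\xi p|=|\xi p|$ by \eqref{eq: moment}. In a chart, \eqref{eq: orbit} gives
\begin{equation}\label{eq: norm}
\|v\|_y\asymp\sum_l|v_l|/\rho_l ,
\end{equation}
since for $j\geq1$ the norm of the map $\h_j\to M$, $\xi\mapsto\xi v$, is comparable to $\sum_{l\geq j}|v_l|$.

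\begin{prop}\label{prop: metric}
Let $v$ be the horizontal lift to $p\in Y_0$ of a tangent vector $\theta$ of $\cS$. Locally on $\tS$, the norm $\|v\|_p$ is comparable to the norm of $\theta$ in a smooth metric on $T_{\tS}(-\log D)$.
\end{prop}

\begin{proof}
Write $p=gy$ as in Proposition~\ref{prop: KN}. Let $\|\cdot\|_p^*$ be the norm dual to $\|\cdot\|_p$ under the Hermitian product. As $\|\cdot\|_p$ is $J$-invariant, this is also its dual under $\omega$. Since $g$ preserves $\omega$, formula \eqref{eq: norm} gives $\|gu\|^*_p\asymp\sum\rho_l|u_l|$. So if $u$ is balanced of level $k$, then
\[
\|gu\|_p\lesssim\rho_k^{-1},\qquad\|gu\|_p^*\lesssim\rho_k .
\]

Let $(u_a)$ be the $g$-translates of a family of balanced vectors, of levels $k_a$, whose Gram determinant is bounded away from zero. Put $\lambda_a=\rho_{k_a}$. The matrix $(\lambda_a\langle u_a,u_b\rangle/\lambda_b)$ is bounded and has the same determinant as the Gram matrix. So its inverse is bounded. If $\sum s_au_a$ is the orthogonal projection of a vector $u$ to the span of the family, then
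\[
\sum_a\frac{s_a}{\lambda_a}\cdot\frac{\lambda_a\langle u_a,u_b\rangle}{\lambda_b}=\frac{\langle u,u_b\rangle}{\lambda_b}=O(\|u\|_p).
\]
Therefore
\begin{equation}\label{eq: gram}
\Bigl\|\sum s_au_a\Bigr\|_p\lesssim\sum|s_a|/\lambda_a\lesssim\|u\|_p .
\end{equation}

Apply this first to the vectors $g\xi y/T_j$, with $\xi$ in bases of the spaces $\gamma_{jk}$. They span $\gamma p$, so the orthogonal projection $\pr$ to $\gamma p$ is bounded for $\|\cdot\|_p$. If $\theta$ is a logarithmic coordinate field, then $v=(1-\pr)g\theta y$ and $\|g\theta y\|_p\lesssim1$. This proves the upper bound.

Now add the vectors $g\theta_by/T_{k_b}$ to the family, where $\theta_b$ runs over the logarithmic coordinate fields. Lemma~\ref{lem: balanced}~d) allows this. If $\theta=\sum\beta_b\theta_b$, then $v$ lies in the span of the enlarged family, with coefficients $\beta_bT_{k_b}$ at the new vectors. So \eqref{eq: gram} gives $\sum|\beta_b|\lesssim\|v\|_p$.
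\end{proof}

\section{The vanishing theorem}\label{sec: vanishing}

\subsection{The quaternionic Nakano inequality}
A Hermitian holomorphic bundle on $\cS$ is \textbf{hyperholomorphic} if its Chern curvature is $J$-invariant. For a real function $\psi$, put
\[
h_\psi(v)=\partial\db\psi(v,\bar v)+\partial\db\psi(Jv,\overline{Jv}).
\]
Let $\tau$ be the antilinear multiplicative operator $\alpha\mapsto J\bar\alpha$ on $(0,*)$-forms. Put $\Theta=\db\tau\db\psi$.

Suppose that $h=h_\psi$ is positive definite. Then $\Theta=\sum_{j=1}^m\theta^j\wedge\tau\theta^j$ for an $h$-orthonormal basis $\{\theta^j,\tau\theta^j\}$ of $(0,1)$-forms. Up to a constant, $d\nu=\sigma^m\wedge\Theta^m$ is a positive measure. For forms with values in a Hermitian bundle, we use the norm $\|u\|^2=\int|u|_h^2\,e^{-\psi}d\nu$.

The following lemma is a weighted form of the identities of \cite{Ver02}.

\begin{lem}\label{lem: nakano}
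For $(0,i)$-forms with values in a hyperholomorphic bundle $E$, the operator $\db\db^*+\db^*\db-(i-m)$ has the form $\delta\delta^*+\delta^*\delta$ for a first order operator $\delta$. Hence $\|\db u\|^2+\|\db^*u\|^2\geq(i-m)\|u\|^2$ for compactly supported $u$.
\end{lem}

\begin{proof}
Extend $\tau$ to a map from $E$-valued to $E^*$-valued forms, using the metric of $E$ multiplied by $e^{-\psi}$. Put $\delta=\tau^{-1}\db\tau$. Let $L$ be multiplication by $\Theta$ and $\Lambda$ its adjoint. Then $[L,\Lambda]=i-m$ in degree $i$. Since $\db\Theta=0$ and $\tau\Theta=\Theta$, both $\db$ and $\delta$ commute with $L$.

Write $\db$ and $\delta$ in terms of the Levi-Civita connection of the hyperk\"ahler metric and the Chern connection of the weighted metric on $E$. Their anticommutator is $\sum d\bar z_a\wedge\tau d\bar z_b\,R(\partial_b,\partial_{\bar a})$, where $R$ is the total curvature. This expression kills $J$-invariant $2$-forms. So only the weight contributes, and $\db\delta+\delta\db=L$.

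Let $\mathsf s$ be the Weyl element of the $SL_2$ generated by $L$ and $\Lambda$. By Weil's formula for the symplectic star operator,
\[
\langle u,v\rangle_h\,e^{-\psi}\,\Theta^m/m!=\pm\,u\wedge\mathsf s\tau v,
\]
with a sign depending only on the degree. The form $\sigma^m$ is holomorphic, so Stokes' theorem gives $\db^*=\pm\mathsf s^{-1}\delta\mathsf s$.

The operator $\delta$ has degree one and commutes with $L$. It is thus a highest vector of a two-dimensional representation of $SL_2$, and $\mathsf s^{-1}\delta\mathsf s=\pm[\Lambda,\delta]$. Comparing symbols fixes the sign: $\db^*=-[\Lambda,\delta]$. Taking adjoints and commuting with $\Lambda$, we get $\delta^*=[\Lambda,\db]$. Hence
\[
(\db\db^*+\db^*\db)-(\delta\delta^*+\delta^*\delta)=-[\Lambda,\db\delta+\delta\db]=[L,\Lambda]=i-m.\qedhere
\]
\end{proof}

\subsection{The potential}
From now until the end of the section we are in the conical case. By \cite{GN92}, the horizontal distribution on $Y_0\to\cS$ is a connection of type $(1,1)$ for all the complex structures. So unitary representations of $\Gamma\cap K$ give hyperholomorphic bundles.

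Put $\kappa=\dim G-\dim H$. For $p\in Y_0$, let $A_p\colon\g/\h\to M$ be the map $\xi\mapsto\xi p$. Define two functions on $\cS$:
\[
\phi_0=\log|p|^2,\qquad\phi_1=\log\det A_p^*A_p .
\]
The function $\phi_1-\kappa\phi_0$ is invariant under dilations. By \eqref{eq: orbit} and Proposition~\ref{prop: KN}, in a chart we have
\begin{equation}\label{eq: det}
e^{\phi_1}\asymp\prod_j|t_j|^{2\kappa_j},\qquad\kappa_j=\dim H_j-\dim H>0 .
\end{equation}

\begin{lem}\label{lem: potential}
The forms $h_{\phi_0}$ and $h_{\phi_1}$ are nonnegative, and $|\partial\phi_i(v)|^2\lesssim h_{\phi_i}(v)$. For $|p|\asymp1$ we have $h_{\phi_0}(v)\asymp|v|^2$ and $h_{\phi_0+\phi_1}(v)\asymp\|v\|_p^2$.
\end{lem}

\begin{proof}
We have $\phi_1=\log|\Lambda^\kappa A|^2$, and $\Lambda^\kappa A$ is a holomorphic section of a hyperholomorphic bundle. Thus $\partial\db\phi_1$ is the sum of a curvature term and of the Fubini--Study norm of the derivative of $p\mapsto\g p$. The curvature term cancels in $h_{\phi_1}$.

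By \eqref{eq: moment}, there are $\xi_a\in\fk$ such that the $\xi_ap$ form an orthonormal basis of $\g p$. Let $\pr$ and $\pr'$ be the orthogonal projections to $\g p$ and $J\g p$. Since $\xi_a$ commutes with $J$,
\[
h_{\phi_1}(v)=\sum_a\bigl(|(1-\pr)\xi_av|^2+|(1-\pr')\xi_av|^2\bigr).
\]
As $\g p\perp J\g p$, this lies between $\sum|\xi_av|^2$ and $2\sum|\xi_av|^2$. Also $\partial\phi_1(v)=\sum\langle\xi_av,\xi_ap\rangle$.

The same computation for the section $p$ shows that $h_{\phi_0}(v)$ lies between $|v|^2/|p|^2$ and $2|v|^2/|p|^2$, and that $\partial\phi_0(v)=\langle v,p\rangle/|p|^2$.
\end{proof}

\subsection{Instanton bundles}
The divisors $D$ and $\Delta$ on $\tS^\circ$ descend to divisors $D_B$ and $\Delta_B$ on $B$. We have $\dim B=2m-1$. Since $\sigma^m$ has weight $2m$,
\begin{equation}\label{eq: KB}
K_B\simeq\cO(2\Delta_B-D_B)\otimes\cO(-2m).
\end{equation}

\begin{definition}
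A vector bundle $\cE$ on $B$ is an \textbf{instanton bundle} if its pullback to $\cS$ has a $\torus$-invariant hyperholomorphic metric which is comparable to a smooth metric on $\cE$.
\end{definition}

Instanton bundles are closed under duals and tensor products. By Proposition~\ref{prop: KN}, the set $Y_0$ has relatively compact image in $\tY^\circ/\torus$. So the bundle $\cM$ associated with the $\Gamma$-module $M$ is an instanton bundle.

The vector $p$ and the form $\omega$ give a monad $\cO(-1)\to\cM\to\cO(1)$. Its cohomology $\cC$ is also an instanton bundle. Indeed, over $Y_0$ it is the subbundle $(\bH p)^\perp$ of $\cM$. As in the ADHM construction, this subbundle is the cohomology of a holomorphic monad for each complex structure. So the projected connection has type $(1,1)$ for all of them.

\begin{thm}\label{thm: vanishing}
Let $\cE$ be an instanton bundle, and let $\cG$ be $\cE(\Delta_B)$ or $\cE(\Delta_B-D_B)$. Then $H^i(B,\cG(a))=0$ in the following two cases:
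\[
i\geq m\ \text{ and }\ a\geq-i;\qquad\qquad i<m\ \text{ and }\ a<-i .
\]
\end{thm}

\begin{proof}
By \eqref{eq: KB}, Serre duality exchanges the two cases and the two choices of $\cG$. So we treat the first case. In Steps 1--3, fix $a\geq-m$.

\emph{Step 1. An estimate.} Let $W=\tS^\circ/2^\bZ$. It is a compact complex orbifold, and we denote the image of $D$ in it by the same letter. For small $\ve>0$, put
\[
\psi=(a+m)\phi_0+\ve(\phi_0+\phi_1),\qquad\psi_\pm=(a+m)\phi_0\pm\ve(\phi_1-\kappa\phi_0).
\]
The metric $h=h_\psi$ descends to $W\setminus D$. By Lemma~\ref{lem: potential} and Proposition~\ref{prop: metric}, it is comparable to a logarithmic metric. In particular it is complete. Since $h\geq\ve h_{\phi_i}$, Lemma~\ref{lem: potential} also gives
\[
|d(\psi_\pm-\psi)|_h\leq C\sqrt\ve,
\]
with $C$ independent of $\ve$.

For a weight $\chi\in\{\psi,\psi_+,\psi_-\}$, consider the $\cE$-valued forms $u$ on $\cS$ which are multiplied by a positive constant under dilation by $2$, the constant being such that $|u|^2_he^{-\chi}d\nu$ is invariant. We integrate this density over $W$. The measure $d\nu$ is homogeneous of degree $2m$. So for $\chi=\psi_\pm$ the constant is $2^a$, and these are the forms on $W\setminus D$ with values in the pullback of $\cE(a)$.

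The operators in Lemma~\ref{lem: nakano} commute with real dilations, so its inequality holds on $W\setminus D$ for $\chi=\psi$. Multiplication by $e^{(\psi-\psi_\pm)/2}$ is an isometry from the space for $\psi_\pm$ to the space for $\psi$. It changes $\db$ and $\db^*$ by operators of norm $O(\sqrt\ve)$. So, for small $\ve$ and for both weights $\psi_\pm$,
\[
\|\db u\|^2+\|\db^*u\|^2\geq\tfrac12\|u\|^2
\]
for compactly supported forms of degree $>m$. By completeness, every $\db$-closed $L^2$ form of degree $>m$ on $W\setminus D$ is $\db$ of an $L^2$ form \cite[Chapter VIII]{Dem}.

\emph{Step 2. Cohomology of $W$.} Use the weight $\psi_-$ if $\cG=\cE(\Delta_B)$, and $\psi_+$ otherwise. Write a form in a chart using a frame of $\cG(a)$ and the $1$-forms $d\bar t_j/\bar t_j$, $d\bar z$. Let $f$ be the vector of coefficients, and $dV$ the Euclidean measure. By Lemma~\ref{lem: charts}, $d\nu\asymp\prod|t_j|^{2c_j-2}dV$. With \eqref{eq: det}, this shows that the squared norm of the form is comparable to
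\[
\int|f|^2\prod_j|t_j|^{2\alpha_j-2}\,dV .
\]
Here $\alpha_j=\ve\kappa_j$ in the first case and $\alpha_j=1-\ve\kappa_j$ in the second. We take $\ve$ so small that $0<\alpha_j<1$.

Since $\alpha_j>0$, smooth $\cG(a)$-valued forms on $W$ are $L^2$. Since $\alpha_j<1$, the Cauchy--Schwarz inequality bounds $\int|f|\prod|t_j|^{-1}dV$ by the $L^2$ norm. So $L^2$ forms have integrable coefficients in the usual basis, and they define currents on $W$.

Let $u$ be a smooth closed form of degree $>m$. By Step 1, $u=\db v$ on $W\setminus D$ with $v\in L^2$. Choose cutoff functions $\eta_n\to1$ which vanish near $D$ and have $|d\eta_n|_h$ bounded. Then $\db\eta_n\wedge v\to0$ in $L^2$, hence as currents. So $u=\db v$ as currents on $W$. Therefore $H^i(W,\cG(a))=0$ for $i>m$.

\emph{Step 3. Cohomology of $B$.} The map $W\to B$ is a principal bundle for the elliptic curve $\torus/2^\bZ$. Its Leray spectral sequence has two rows, both equal to $H^\bullet(B,\cG(a))$. So we get exact sequences
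\[
H^{i+1}(W,\cG(a))\to H^i(B,\cG(a))\to H^{i+2}(B,\cG(a)).
\]
By descending induction on $i$, we have $H^i(B,\cG(a))=0$ for $i\geq m$.

\emph{Step 4. The sharp bound.} We prove by induction on $j\geq0$, for all instanton bundles at once, that $H^i(B,\cG(a))=0$ for $i\geq m+j$ and $a\geq-m-j$. Step 3 is the case $j=0$.

Suppose the claim holds for $j$, and let $i,a$ be in this range. The bundle $\cQ=\cM/\cO(-1)$ is an extension of $\cO(1)$ by $\cC$. So $H^i(\cG\otimes\cQ(a))=0$. In the exact sequence
\[
H^i(\cG\otimes\cQ(a))\to H^{i+1}(\cG(a-1))\to H^{i+1}(\cG\otimes\cM(a)),
\]
the last term vanishes as well. This proves the claim for $j+1$.
\end{proof}

\section{Perverse coherent sheaves on Higgs branches}\label{sec: perverse}

\subsection{Tautological bundles}
The subbundle $\widetilde\g$ is isotropic and $H$-stable. Let $\cN$ be the sum of the nontrivial $H$-isotypic components of $\widetilde\g^{\perp_\omega}/\widetilde\g$. Let $P\to\tY$ be the bundle of its $H$-equivariant symplectic frames, and $F$ the structure group. Then $P$ is a smooth variety. It is a principal bundle over $\tS$ for the reductive group $\Pi=\Gamma\times F$.

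In the situation of (L), the bundle $\cN$ is the sum of $\cN'$ and the constant bundle $N^{\g_x}/V$. So the pullback of $P$ to $V\times\tS'$ is induced from $P'$. In the conical case, $P$ is the pullback of $Q=P|_B$.

Over $Y_0$, we realize $\cN$ inside $(\g p\oplus J\g p)^\perp$. The unitary frames form a reduction $P_c$ of $P|_\cS$ to a maximal compact subgroup $\Pi_c$. For each complex structure, $(\g p\oplus J\g p)^\perp$ is the cohomology of the holomorphic monad $\g/\h\to M\to(\g/\h)^*$. So $P_c$ has a connection with $J$-invariant curvature. Moreover, $\bH^\times$ acts on $P_c$: it moves $p$, while the space $(\g p\oplus J\g p)^\perp$ and the frame stay the same.

Let $v$ be a $G$-invariant holomorphic vector field on a saturated open subset of $M$. Suppose that $L_v\omega=2\beta\omega$ and $v(\mu)=2\beta\mu$ for a constant $\beta$. Its flow lifts to $\tY$. At time $s$ it acts on frames by $e^{-\beta s}$ times its differential. This defines a section $v_P$ of the Atiyah algebroid $\cA=T_P/\Pi$. The construction respects brackets and the identification (L). It applies to the Euler field $\eu$, and to the Hamiltonian fields $\xi_f$ of invariant functions $f$. On $P_c$, the field $\eu_P$ generates the action of $\torus\subset\bH^\times$.

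\begin{definition}
A \textbf{tautological bundle} on an open substack of $\tS$ is a holomorphic vector bundle with an action of $\cA$.
\end{definition}

Such an action is the same as a $\Pi$-invariant flat connection on the pullback of the bundle to $P$. Over a connected base, the universal cover of a component of $P$ is a principal bundle for a complex Lie group $\widehat\Pi$. Passing to flat sections identifies tautological bundles with finite-dimensional holomorphic representations of $\widehat\Pi$.

\begin{lem}\label{lem: taut}
\begin{enumerate}[a)]
\item Let $\cU\subset\cS$ be open, with complement of codimension $\geq2$. A tautological bundle on $\cU$ extends uniquely to a tautological bundle on $\tS$. The action of $\eu_P$ on it integrates to $\torus$.
\item In the conical case, a tautological bundle on $\tS$, with this $\torus$-action, is the pullback of a bundle on $B$. The latter is a direct summand of an iterated extension of instanton bundles, so it satisfies the conclusion of Theorem~\ref{thm: vanishing}.
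\end{enumerate}
\end{lem}

\begin{proof}
a) The bundle $P|_\cS$ retracts to $P_c$, where the action of $U(1)\subset\torus$ extends to the simply connected group of unit quaternions. So the $U(1)$-orbits in $P|_\cS$ are contractible loops.

By (L) and (C), a small loop around a component of $D$ in $P$ is a $U(1)$-orbit in $P'|_{\cS'}$. It is contractible there, and a dilation moves the homotopy into the neighborhood where (L) holds. Hence $P|_\cU\subset P$ induces isomorphisms on $\pi_0$ and $\pi_1$. This gives the extension. The monodromy of $\eu_P$ is the monodromy along a $U(1)$-orbit, so it is trivial.

b) The variety $P$ is a line bundle over $Q$, and $\eu_P$ dilates its fibers. This gives the first claim.

For the second, we may take $B$ connected. By Lemma~\ref{lem: pi1}, its universal cover $\widehat B$ is finite over $B$, and a bundle on $B$ is a summand of the direct image of its pullback. Let $Q_1$ be a component of the pullback of $Q$ to $\widehat B$. It is a principal bundle for the identity component $\Pi^0$. Its universal cover $\widehat Q$ is a principal bundle for $\widehat\Pi^0$, a central extension of $\Pi^0$ by
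\[
C=\pi_1(Q_1)=\pi_1(\Pi^0)/\operatorname{im}\pi_2(\widehat B).
\]
It suffices to consider an irreducible representation of $\widehat\Pi^0$. The group $C$ acts on it by a character.

A homomorphism $C\to\bZ$ comes from a character $\chi$ of $\Pi^0$ whose line bundle on $\widehat B$ has zero Chern class. By Hodge theory $H^1(\widehat B,\cO)=0$, so this line bundle is trivial. Hence there is a $\chi$-semi-invariant function $f\colon Q_1\to\torus$. For $s\in\bC$, the function $f^s$ on $\widehat Q$ trivializes the line bundle of the character $\chi^s$ of $\widehat\Pi^0$.

Twisting by such characters does not change the holomorphic bundle. So we may assume that the character of $C$ has finite order. The representation then factors through a finite cover of $\Pi^0$, and it is unitary for the preimage of $\Pi_c^0$. The connection on $P_c$ makes the associated bundle hyperholomorphic. By Proposition~\ref{prop: KN}, $P_c$ has relatively compact image in $Q$, so the metric is comparable to a smooth one. The direct image on $B$ is therefore an instanton bundle.
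\end{proof}

\subsection{Simple modules on a leaf}
We now assume that $X$ is a symplectic singularity. A graded Poisson sheaf is a module over the Lie algebroid $\Omega_X\oplus\cO_X\hbar$, where $\hbar$ acts as the grading operator \cite[Section 4.2]{Dum25}. We regard it as a module over
\[
\cL=\Omega_{M\git G}|_X\oplus\cO_X\hbar .
\]

Let $x\in Z_0$. In the model \eqref{eq: model}, let $\eu_x$ be the vector field with weight $1$ on $N$ and weight $2$ on $(\g/\g_x)^*$. Like $\eu$, it multiplies $\omega$ and $\mu$ by $2$. So the contraction of $\eu_x-\eu$ with $\omega$ is a closed invariant $1$-form vanishing along the orbits. A neighborhood of $Gx$ retracts equivariantly to $Gx$, so $\eu_x-\eu=\xi_f$ for an invariant holomorphic function $f$. We put
\[
\epsilon_x=\hbar+df .
\]
This is a local analytic section of $\cL$. Its anchor is the Euler field of the Higgs branch of $N$.

Fix a leaf $S$, and let $H$ be the stabilizer of a point of $Z_0$ over $S$. By (L), the substack $\cU=\pi^{-1}(S)$ is open in $\cS$, and it is proper and \'etale over $S$. We discard the components of $\tS$ that do not meet $\cU$. The boundary of $S$ has codimension $\geq2$ in $\overline S$, so $\cS\setminus\cU$ has codimension $\geq2$.

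\begin{lem}\label{lem: weight}
Let $E$ be a simple graded Poisson module on $S$. There are an integer $w=w(E)$ and a structure of tautological bundle on $\pi^*E$ such that $df$ acts by $(\xi_f)_P$ and $\hbar$ acts by $\eu_P+w$. For $x\in S$, the operator $\epsilon_x$ acts on the fiber $E_x$ by $w$.
\end{lem}

\begin{proof}
The map $f\mapsto(\xi_f)_P$ satisfies the Leibniz rule. Indeed, the extra term in the linearization of $\xi_{fg}$ is $df\otimes\xi_g+dg\otimes\xi_f$. It kills $\cN$, because $df$ and $dg$ are $H$-invariant. Together with $\hbar\mapsto\eu_P$, we get a homomorphism of Lie algebroids $\pi^*\cL\to\cA$ on $\cU$.

We compute it in the model \eqref{eq: model} at a point $x$ with stabilizer $H$. Here $N=V\oplus\cN_x$, and $M\git G$ is locally the Poisson product $V\times\operatorname{Spec}\fb$, where
\[
\fb=\bC[(\g/\h)^*\oplus\cN_x]^H .
\]
Grade $\fb$ by $\eu_x$. Then $\fb_1=0$, and $\fb_2=\gamma\oplus\mathfrak{sp}(\cN_x)^H$ is the Lie algebra of $\Pi$. Locally,
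\[
\cL|_S=\Omega_V\oplus(\cO_V\otimes\fb_{>0}/\fb_{>0}^2)\oplus\cO_V\epsilon_x,\qquad P=V\times\Pi .
\]
Functions on $V$ give the vector fields along $V$. The space $\fb_2$ gives the invariant vector fields along $\Pi$. An element of $\fb_{\geq3}$ gives zero, since its differential vanishes along $Y$ and its Hessian vanishes on $N$. Finally, $\epsilon_x$ gives the Euler field of $V$.

So the homomorphism is surjective. Let $\cK$ be its kernel, and $\cK_+\subset\cK$ the part with zero coefficient of $\hbar$. These ideals are stable under $N_G(H)$, so they descend to $S$. Locally, $\cK_+$ is spanned by $\fb_{\geq3}$.

We have $[\epsilon_x,df]=(k-2)df$ for $f\in\fb_k$. So $\cK_+$ strictly raises the eigenvalues of $\epsilon_x$ on $E_x$. Thus $\cK_+E$ is a proper submodule, and it is zero.

The coefficient of $\hbar$ identifies $\cK/\cK_+$ with $\cO_S$. The section $1$ is central in $\cL|_S/\cK_+$, so it acts on $E$ by a scalar $w$. Subtracting $w$ from the action of $\hbar$, we get an action of $\cA$. Both $\hbar$ and $\eu_P$ integrate to $\torus$, the latter by Lemma~\ref{lem: taut}~a). So $w\in\bZ$. The last claim holds because the image of $\epsilon_x$ in $\cA$ vanishes at $x$.
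\end{proof}

\subsection{Purity}
We use the following description of the IC-extension \cite[Section 3]{Dum25}. Let $\cF$ be a complex of graded Poisson sheaves, with coherent cohomology supported on $\overline S$, whose restriction near $S$ is $E'[m]$ for a module $E'$ on $S$. Suppose that, for each leaf $S'\subset\overline S\setminus S$, both $\cF$ and $\bD\cF$ have cohomology along $S'$ only in degrees $<-\frac12\dim S'$. Then $\cF\simeq\IC(S,E'[m])$.

\begin{proof}[Proof of Theorems~\ref{thm: A} and~\ref{thm: C}]
Let $\cE$ be the tautological extension of $\pi^*E$ given by Lemmata~\ref{lem: taut} and~\ref{lem: weight}. We grade it by $\eu_P+w$.

We first check that $\cE$ is algebraic. For $x=0$, the decomposition (L) is global. So $\cE$ is either trivial or pulled back from the proper stack $B'$, where GAGA applies. The isomorphism $\cE|_\cU\simeq\pi^*E$ is algebraic as well. Indeed, it is a homogeneous holomorphic section of a graded reflexive sheaf on a normal affine cone, defined outside codimension $2$.

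The fields $(\xi_f)_P$ act on $\cE$ and preserve the components of $D$. The identities defining a graded Poisson module over $X$ hold on $\cU$, hence everywhere. So the \v Cech complex of a $\torus$-stable affine cover of the coarse space makes
\[
\cF=R\pi_*\,\cE(\Delta)[m]
\]
a complex of graded Poisson sheaves. Its restriction near $S$ is $(E\otimes\pi_*\cO|_S)[m]$. Since $K_{\tS}=2\Delta-D$, Grothendieck duality gives an isomorphism of underlying complexes
\[
\bD\cF\simeq R\pi_*\,\cE^*(\Delta-D)[m].
\]

Let $x$ lie in a leaf $S'\subset\overline S\setminus S$ of dimension $2d$. The preimage of a small neighborhood of $x$ is a finite disjoint union of pieces as in (L). Their base points in $Z_0$ are $K$-conjugate, so we may use the same normal form for all of them.

On the cover $V\times\tS'$ of a piece, $P$ is induced from $P'$. So $\cE$ becomes the pullback of a tautological bundle $\cE'$ on $\tS'$. The operator $\epsilon_x$ acts on it by $(\eu_x)_P+w$, and $(\eu_x)_P$ is the sum of the Euler field of $V$ and $\eu_{P'}$. Hence the analytic stalk of $R^i\pi_*\cE(\Delta)$ at $x$ is a direct summand of a finite sum of stalks of graded modules
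\[
\bC[V]\otimes H^i(\tS',\cE'(\Delta)).
\]
The operator $\epsilon_x$ acts on these by the degree plus $w$.

Put $2c=\dim\cS'=2m-\dim V$. Since $V\supset N^{G_x}$, we have $c\leq m-d$. If $c=0$, then $\tS'$ is a point, and the only cohomology is $H^0$, in degree $0$. If $c>0$, then $\Delta$ contains the zero section $B'$ with multiplicity $c$. So
\begin{equation}\label{eq: cone}
H^i(\tS',\cE'(\Delta))=\bigoplus_{a\geq-c}H^i\bigl(B',\cE'(\Delta_{B'})(a)\bigr),
\end{equation}
where the summand indexed by $a$ has degree $a$. By Lemma~\ref{lem: taut}~b) and Theorem~\ref{thm: vanishing}, this is zero for $i\geq c$, and for $i<c$ it lives in degrees $a\geq-i$. The same holds for $\cE'^*(\Delta-D)$, where the sum runs over $a>-c$ and the twist is $\Delta_{B'}-D_{B'}$.

In all cases, the $i$-th direct images vanish at $x$ for $i\geq m-d$. So $\cF$ and $\bD\cF$ have cohomology along $S'$ only in degrees $<-d$. The trace map splits $E$ off $E\otimes\pi_*\cO|_S$. This proves Theorem~\ref{thm: C}.

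The computation also shows that the eigenvalues of $\epsilon_x$ on $\cH^{i-m}(\cF)\otimes\bC_x$ are integers $\geq w-i$. For $w=m$ and $i=m-k$, this is the bound of Theorem~\ref{thm: A}. At points of $S$ the bound is Lemma~\ref{lem: weight}.
\end{proof}

\subsection{The canonical basis}
We first check that $\chi_S$ is well defined. By Lemma~\ref{lem: weight}, the weights of the composition factors of a module on $S$ are the eigenvalues of $\epsilon_x$ on its fiber at any $x\in S$. The weights of $(\cI/\cI^2)|_S$ are positive. So if the eigenvalues on $\cM\otimes\bC_x$ are $\geq k$, then the weights of $(\cI^n\cM/\cI^{n+1}\cM)|_S$ are $\geq k+n$. Thus the series converges, and
\begin{equation}\label{eq: chi}
\chi_S[\cM]\in q^{\,k-\frac12\dim S}R(S)[[q]].
\end{equation}
It is additive in exact sequences by the Artin--Rees lemma.

\begin{proof}[Proof of Theorem~\ref{thm: B}]
By \cite[Section 3]{Dum25}, the classes of simple perverse sheaves form a $\bZ$-basis of $K(X)$. So the $b_E$, with $E$ normalized, form a $\bZ[q^{\pm1}]$-basis.

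Let $E$ live on $S$. Then $\chi_S(b_E)=[E]$. Along a leaf $S'\neq S$, the sheaf $\cH^{-k}(\IC(E))$ vanishes unless $k>\frac12\dim S'$. So Theorem~\ref{thm: A} and \eqref{eq: chi} give
\[
\chi_{S'}(b_E)\in qR(S')[[q]].
\]
In particular $b_E\in\bL$. Now let $b=\sum c_E(q)b_E$ be nonzero, and let $q^n$ be the lowest power occurring in the $c_E$. The coefficient of $q^n$ in $\chi_S(b)$ is $\sum c_{E,n}[E]$, summed over the $E$ on $S$. It is nonzero for some $S$. Hence $\bL=\bigoplus\bZ[q]\,b_E$.

We have $\bD\IC(E)=\IC(E^*\otimes\omega_S)$, where vector fields act on $\omega_S$ by the Lie derivative. The weight of $\omega_S$ is $2m$, so $E^*\otimes\omega_S$ is again normalized. Thus $\bD$ permutes the $b_E$, and $\bL\cap\bD\bL=\bigoplus\bZ\,b_E$. The constant terms of the local characters recover the coefficients of an element of this group, which proves uniqueness.
\end{proof}

\begin{rem}\label{rem: algorithm}
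Start with any class $b$ supported on $\overline S$ which restricts to $[E]$. Suppose that $b-b_E$ involves no basis element from a leaf strictly above $S'$, where $S'\subset\overline S\setminus S$. Let $\sum c_{E'}(q)b_{E'}$ be the part of $b-b_E$ coming from $S'$. The terms of the $c_{E'}$ of degree $\leq0$ are the terms of degree $\leq0$ of $\chi_{S'}(b)$. The terms of positive degree are read off from $\chi_{S'}(\bD b)$ in the same way. Subtracting and moving on to smaller leaves, we reach $b_E$.
\end{rem}

\section{Examples}\label{sec: examples}

\subsection{Quiver varieties and hypertoric varieties}
Theorems~\ref{thm: A}--\ref{thm: C} apply to $\mathfrak M_0(\mathbf v,\mathbf w)$ for any quiver, with loops allowed, and to any affine hypertoric variety. No symplectic resolution or torus action with isolated fixed points is needed. In the conical case, for $E$ normalized on $S\neq\{0\}$, formula \eqref{eq: cone} gives
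\[
H^{-k}\bigl(X,\IC(S,(E\otimes\pi_*\cO|_S)[m])\bigr)_n=H^{m-k}\bigl(B,\cE_B(\Delta_B)(n-m)\bigr)\qquad(k\geq1),
\]
where $\cE_B$ is the bundle on $B$ from Lemma~\ref{lem: taut}~b). So the individual cohomology groups of the IC-extension are those of a vector bundle on a proper orbifold.

\subsection{Nilpotent cones}
Let $X$ be the nilpotent cone of a classical Lie algebra. By \cite[Theorem~5.1]{Dum25}, the simple graded perverse Poisson sheaves are the simple graded perverse coherent sheaves of \cite{Bez00} for the simply connected group. Theorem~\ref{thm: A} then gives weight estimates of the kind obtained in \cite{Bez06, Bez09}, without the Langlands dual group. Theorem~\ref{thm: C} describes the complexes themselves. To our knowledge, such descriptions were known only in special cases; see \cite{AH19}.

\begin{example}
Let $G=\torus$, $M=\bC^n\oplus(\bC^n)^*$ with $n\geq3$, and $H=1$. Then $X$ is the closure of the minimal nilpotent orbit in $\mathfrak{sl}_n$, and $m=n-1$. The stack $B$ is a $\mu_2$-gerbe over the incidence divisor $I\subset\bP^{n-1}\times\bP^{n-1}$, and $D_B$ is empty. The character $k$ of $G$ gives an instanton line bundle $\cE$ with
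\[
H^i(B,\cE(a))=H^i\bigl(I,\cO(\tfrac{a+k}2,\tfrac{a-k}2)\bigr)\qquad\text{for }a\equiv k\pmod 2 .
\]
In this case Theorem~\ref{thm: vanishing} also follows from Bott's theorem. For $k=n$ and $a=2-n$ we get $H^{n-2}(I,\cO(1,1-n))=\bC$. So the range in Theorem~\ref{thm: vanishing} cannot be enlarged.
\end{example}

\end{document}
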